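\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\one}{\mathbf 1}
\newcommand{\tn}[1]{|||#1|||}

\begin{document}

\title[Majorisation for tensor powers]{Geometric means, fidelity and majorisation for tensor powers of positive definite matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We find the optimal rate at which tensor powers of one tuple of positive definite density matrices can be mapped exactly onto those of another by completely positive trace preserving maps. It is expressed through Schatten norms of products of matrix geometric means. These quantities include the ones behind the Wasserstein, Hellinger and Cartan geometries, and they generate all additive monotone divergences.
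\end{abstract}

\section{Introduction}

Let $X$ and $Y$ be complex positive definite matrices, and let
$X\#_tY=X^{1/2}(X^{-1/2}YX^{-1/2})^tX^{1/2}$. The sum $\sum_i\sqrt{x_iy_i}$ has four familiar noncommutative versions, which satisfy
\begin{equation}\label{four}
\tr X\#_{1/2}Y\le \tr e^{(\log X+\log Y)/2}\le \tr X^{1/2}Y^{1/2}\le \tr (X^{1/2}YX^{1/2})^{1/2}.
\end{equation}
The first two are the traces of the Cartan mean and the log Euclidean mean. The third defines the Hellinger distance, whose barycentre is the power mean of order $1/2$. The fourth is the \emph{fidelity}. It defines the Bures--Wasserstein distance, whose barycentre is the Wasserstein mean. Bhatia, Jain and Lim \cite{BJL} compared these four means of several matrices by majorisation, with tensor powers as their main tool.

Each quantity in \eqref{four} is multiplicative on tensor products, and can only increase when a \emph{channel} (a completely positive trace preserving map) is applied to both matrices. We ask for all noncommutative extensions with these two properties, in any number of variables, and for the order relation that they jointly describe.

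Fix $m$. A \emph{density matrix} is a positive semidefinite matrix of trace $1$. A \emph{tuple} will mean an $m$-tuple $A=(A_1,\dots,A_m)$ of positive definite density matrices of the same size. Tensor products of tuples are taken componentwise. If $B$ is another tuple, possibly of matrices of a different size, we say that $B$ is \emph{majorised} by $A$, and write $B\prec A$, if there is a channel $\Phi$ with
\[
\Phi(A_j)=B_j,\qquad 1\le j\le m .
\]
For $m=2$ and $A_2=B_2=I/n$ this is ordinary majorisation between the eigenvalues of $B_1$ and $A_1$. For diagonal matrices it is Blackwell's order on statistical experiments. The \emph{conversion rate} is
\[
R(A,B)=\lim_{k\to\infty}\frac1k\sup\{l: B^{\otimes l}\prec A^{\otimes k}\};
\]
the limit exists in $[0,\infty]$ by superadditivity. A \emph{divergence} is a real function $D$ on tuples of all sizes such that
\[
D(A\otimes B)=D(A)+D(B),\qquad B\prec A\ \Longrightarrow\ D(B)\le D(A).
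\]
Every tuple majorises $(1,\dots,1)$, so $D\ge0$.

In the commuting case both notions are understood. Mu, Pomatto, Strack and Tamuz \cite{MPST} showed that for $m=2$ the R\'enyi divergences determine the rate and generate all divergences. Farooq, Fritz, Haapasalo and Tomamichel \cite{FFHT} found the rate for every $m$. For noncommuting matrices there are partial results. When $m=2$ and a vanishing error is allowed in one of the two equations, the rate is a ratio of relative entropies \cite{BST,WW}. Exact conversion has been treated for pairs of flat states, a class built from pure states \cite{VTH}. Bunth and Vrana \cite{BV} studied a one-sided relaxation of $\prec$, obtained explicit conditions under a commutativity hypothesis, and used geometric means to construct new divergences. Haapasalo \cite{Ha} showed that divergences are integrals over an abstractly defined spectrum. To our knowledge, neither that spectrum nor the rate $R$ has been identified for general noncommuting tuples, even for $m=2$.

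To state our result we need a classical construction. Let $\mathbb T$ be the unit circle with normalised Lebesgue measure. Let $W$ be a measurable function on $\mathbb T$ taking finitely many positive definite values. By the Wiener--Masani theorem \cite{WM} there is a matrix function $F$ on the unit disk, with $F$ and $F^{-1}$ bounded and holomorphic, such that $FF^*=W$ almost everywhere on $\mathbb T$. It is unique up to a constant unitary right factor, and we normalise it by $F(0)>0$. Taking transposes gives also a factorisation in the order $F^*F$.

A \emph{colouring} is a measurable map $\sigma:\mathbb T\to\{0,1,\dots,m\}$. Let $t(\sigma)$ be the measure of the set $\{\sigma\neq0\}$. Given a tuple $A$, put $A_0=I$ and
\begin{equation}\label{mean}
S_\sigma(A)=F(0)F(0)^*,\qquad\text{where } F(\zeta)F(\zeta)^*=A_{\sigma(\zeta)}\ \text{ on }\mathbb T .
\end{equation}
This is a geometric mean of $I,A_1,\dots,A_m$, familiar from prediction theory and complex interpolation \cite{CC}. If the $A_j$ commute, it equals $\prod_jA_j^{w_j}$, where $w_j$ is the measure of $\{\sigma=j\}$. If $\sigma$ takes only two values $i$ and $j$, it equals $A_i\#_{w_j}A_j$.

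Let $\|\cdot\|_p$ be the Schatten norms, and $\|\cdot\|=\|\cdot\|_\infty$. For two colourings $\sigma,\tau$ put
\[
P_A=S_\sigma(A),\qquad Q_A=S_\tau(A),\qquad s=\tfrac12\big(t(\sigma)+t(\tau)\big),
\]
and, with $1/0=\infty$, define
\begin{align}
D_0^{\sigma,\tau}(A)&=-\log\big\|P_A^{1/2}Q_A^{1/2}\big\|_{1/s},\label{D0}\\
D_j^{\sigma,\tau}(A)&=\log\big\|P_A^{-1/2}A_jQ_A^{-1/2}\big\|_{1/(1-s)},\qquad 1\le j\le m.\label{Dj}
\end{align}
Let $\mathcal D$ be the set of all these functions. Our main result is the following.

\begin{thm}\label{main}
For any two tuples $A$ and $B$ the following are equivalent.
\begin{itemize}
\item[(i)] $D(B)\le D(A)$ for all $D\in\mathcal D$.
\item[(ii)] There are integers $l_k=o(k)$ such that $B^{\otimes k}\prec A^{\otimes(k+l_k)}$ for all $k$.
\end{itemize}
The conversion rate is
\begin{equation}\label{rate}
R(A,B)=\inf\left\{\frac{D(A)}{D(B)}:\ D\in\mathcal D,\ D(B)>0\right\}.
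\end{equation}
\end{thm}

In particular, if this infimum exceeds $1$, then $B^{\otimes k}\prec A^{\otimes k}$ for all large $k$. The theorem also leads to a description of all divergences.

\begin{thm}\label{all}
A real function on tuples is a divergence if and only if it lies in the closure, for pointwise convergence, of the convex cone generated by $\mathcal D$.
\end{thm}

The quantities \eqref{four} arise from the simplest colourings. With $\sigma\equiv1$ and $\tau\equiv2$, the norm in \eqref{D0} is the fidelity of $A_1$ and $A_2$. With $\sigma=\tau$ taking the values $1,2$, it is $\tr A_1\#_tA_2$. With $P_A=A_1^t$ and $Q_A=A_2^t$, it gives the Hellinger quantity at $t=1/2$ and the log Euclidean one as $t\to0$. In Section 3 we show that the $\alpha$-$z$ R\'enyi divergences are included too, and that the previously familiar divergences are not enough.

\section{Proofs}

We begin with the easy half of Theorem \ref{main}. The use of complex interpolation to prove monotonicity under channels goes back to Beigi \cite{Be}.

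\begin{prop}\label{dpi}
Every member of $\mathcal D$ is a divergence.
\end{prop}

\begin{proof}
The factorisation \eqref{mean} respects tensor products, and this gives additivity. Let $\Phi(Z)=\sum_eK_eZK_e^*$ be a channel with $\Phi(A_j)=B_j$. Write $A_\sigma=FF^*$, $B_\sigma=GG^*$ and $L_e=G^{-1}K_eF$. On $\mathbb T$ we have $\sum L_e^*L_e=I$ where $\sigma=0$, and $\sum L_eL_e^*=I$ where $\sigma\ne0$.

Let $t=t(\sigma)$. Let $h$ be holomorphic in the disk, with $h(0)=t$ and with real part the Poisson integral of the indicator of $\{\sigma\ne0\}$. For positive definite density matrices $X,Y$, the function $(Y^{h/2}L_eX^{(1-h)/2})_e$ is bounded and holomorphic, and has Euclidean norm $1$ on $\mathbb T$. Hence
\begin{equation}\label{kraus}
\sum_e\big\|Y^{t/2}L_e(0)X^{(1-t)/2}\big\|_2^2\le1 .
\end{equation}
The same holds for the matrices $L'_e$ and the number $t'$ attached to $\tau$.

Let $Z,W$ be invertible, with $\|Z\|_{1/s}=\|W\|_{1/(1-s)}=1$. By the polar decomposition we can write
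\[
Z=Y^{t/2}UY'^{\,t'/2},\qquad W=X'^{\,(1-t')/2}VX^{(1-t)/2},
\]
with contractions $U,V$ and positive definite density matrices $X,X',Y,Y'$. Then \eqref{kraus} and the Cauchy--Schwarz inequality give
$|\tr\sum_eL_e(0)^*ZL'_e(0)W|\le1$. So the map $Z\mapsto\sum_eL_e(0)^*ZL'_e(0)$ is a contraction for $\|\cdot\|_{1/s}$. In other words, for all $Z$,
\[
\big\|P_A^{1/2}\Phi^*(Z)Q_A^{1/2}\big\|_{1/s}\le\big\|P_B^{1/2}ZQ_B^{1/2}\big\|_{1/s}.
\]
The choice $Z=I$ gives the assertion for \eqref{D0}. The dual inequality is
\[
\big\|P_B^{-1/2}\Phi(Z)Q_B^{-1/2}\big\|_{1/(1-s)}\le\big\|P_A^{-1/2}ZQ_A^{-1/2}\big\|_{1/(1-s)},
\]
and the choice $Z=A_j$ gives the assertion for \eqref{Dj}.
\end{proof}

Thus (ii) implies (i). The converse is proved in three stages. We first find a linear map that performs the conversion exactly, and is a difference of two completely positive maps of subexponential size. From its positive part we build a completely positive map that performs the conversion with exponentially small error. A polynomial identity then combines the two.

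From now on $A$ and $B$ satisfy (i), and consist of $n\times n$ and $n'\times n'$ matrices. If $A_i=A_j$, then \eqref{Dj} with $\sigma\equiv\tau\equiv i$ shows that $B_j\le B_i$, so $B_j=B_i$ and one index can be dropped. We therefore assume that the $A_j$ are distinct. Put $H_0=\mathbb C^n$ and $H_j=\mathbb C^{n'}$ for $1\le j\le m$.

A \emph{margin} of degree $k$ is a list $X=(X_0,\dots,X_m)$ of Hermitian operators $X_i$ on $H_i^{\otimes k}$ such that
\[
\tr A_j^{\otimes k}X_0=\tr B_j^{\otimes k}X_j,\qquad 1\le j\le m .
\]
Sums, tensor products and inequalities of margins are understood componentwise, and $\|X\|=\max_i\|X_i\|$. The margin $(I,\dots,I)$ is denoted by $\one$, or $\one_k$. Let $\Sigma$ be the compact set of all pairs $z=(i,\rho)$, where $0\le i\le m$ and $\rho$ is a density matrix on $H_i$. The \emph{value} of $X$ at $z$ is $X(z)=\tr\rho^{\otimes k}X_i$.

The \emph{cost} $\kappa(X)\in[0,\infty]$ is the least integer $l$ for which there is a completely positive map $\Phi$, from operators on $(\mathbb C^n)^{\otimes(k+l)}$ to operators on $(\mathbb C^{n'})^{\otimes k}$, with
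\[
\Phi^*(I)=X_0\otimes I,\qquad \Phi\big(A_j^{\otimes(k+l)}\big)=(B_j^{1/2})^{\otimes k}X_j(B_j^{1/2})^{\otimes k}.
\]
We have to prove that $\kappa(\one_k)=o(k)$. Extra inputs can be discarded, and so
\begin{equation}\label{rules}
\kappa(aX+bY)\le\max\{\kappa(X),\kappa(Y)\},\qquad \kappa(X\otimes Y)\le\kappa(X)+\kappa(Y)
\end{equation}
for $a,b\ge0$. Averaging a margin over permutations of the tensor factors does not change its values or increase its cost.

We call a margin of degree $k$ \emph{tame} if $e^{-k}a\one\le X\le a\one$ for some $a>0$. Recall that finitely many distinct density matrices can be told apart from $l$ copies with error probability exponentially small in $l$. (Apply an informationally complete measurement to each copy and use Hoeffding's inequality.)

\begin{prop}\label{tame}
There is a constant $C\ge1$ such that $\kappa(X)\le Ck$ for every tame margin $X$ of degree $k\geq1$.
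\end{prop}

\begin{proof}
Take $a=1$. Let $\omega_j$ be $(B_j^{1/2})^{\otimes k}X_j(B_j^{1/2})^{\otimes k}$ divided by its trace. Then $\omega_j\ge e^{-C'k}I$ for a constant $C'$. Choose $E_1,\dots,E_m\ge0$ on $(\mathbb C^n)^{\otimes l}$, with sum $I$, such that the stochastic matrix $\theta_{ji}=\tr A_j^{\otimes l}E_i$ is $I+O(e^{-cl})$, where $c>0$. If $l=Ck$ with $C$ a large integer, the matrices $\omega_i'=\sum_j(\theta^{-1})_{ij}\omega_j$ are positive and have trace $1$. The map $\Phi(Z)=\sum_i\tr[Z(X_0\otimes E_i)]\,\omega'_i$ has the required properties.
\end{proof}

We shall use some standard facts about tensor powers; see \cite{CKR,CM}. An operator on $(\mathbb C^d)^{\otimes k}$ is called \emph{invariant} if it commutes with permutations of the factors. We write $\poly(k)$ for a quantity bounded by a polynomial in $k$.

The projection onto symmetric tensors is $\binom{k+d-1}{k}\int(\psi\psi^*)^{\otimes k}d\psi$, the integral being over unit vectors. An invariant $P\ge0$ is a partial trace of $vv^*$ for a symmetric vector $v\in(\mathbb C^d\otimes\mathbb C^d)^{\otimes k}$. It follows that there is a probability measure $d\rho$ on density matrices such that, for all invariant $P\ge0$,
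\begin{equation}\label{definetti}
\|P\|\le\poly(k)\int\tr P\rho^{\otimes k}\,d\rho .
\end{equation}

By Schur--Weyl duality $(\mathbb C^d)^{\otimes k}=\bigoplus_\lambda\mathcal U_\lambda\otimes\mathcal S_\lambda$, where $\lambda$ runs over partitions of $k$ into at most $d$ parts. The number of summands and $\dim\mathcal U_\lambda$ are $\poly(k)$. We have $\log\dim\mathcal S_\lambda=k\,\mathsf h(\lambda/k)+O(\log k)$, where $\mathsf h$ is the Shannon entropy. Every weight of $\mathcal U_\lambda$ is majorised by $\lambda$. The invariant operators are those of the form $T=\bigoplus T_\lambda\otimes I$. For such $T$ the orthogonality relations on the unitary group give
\[
\int|\tr TU^{\otimes k}|^2dU=\sum_\lambda\frac{(\dim\mathcal S_\lambda)^2}{\dim\mathcal U_\lambda}\|T_\lambda\|_2^2 ,
\]
and hence, by the Cauchy--Schwarz inequality,
\begin{equation}\label{tracenorm}
\|T\|_1\le\poly(k)\max_U|\tr TU^{\otimes k}| .
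\end{equation}

We also need Poletsky's description of polynomial hulls \cite{Po,LS}. Let $\mathcal K$ be a compact subset of an open ball $\mathcal B\subset\mathbb C^N$, and suppose that $|p(\Xi)|\le\max_{\mathcal K}|p|$ for all polynomials $p$. Then for every open $O\supset\mathcal K$ and $\varepsilon>0$ there is a holomorphic map $f$ from a neighbourhood of the closed disk into $\mathcal B$, with $f(0)=\Xi$, such that $f(\zeta)\in O$ for all $\zeta\in\mathbb T$ outside a set of measure $\varepsilon$.

The next proposition is the only place in the three stages where (i) is used. Comparison of submultiplicative norms with supremum norms, which is part of its proof, has been studied in general by Finski \cite{Fi}.

\begin{prop}\label{signed}
For all $k\geq m$ there are invariant margins $M_k\ge0$ of degree $k$ such that $\kappa(M_k)=\kappa(\one+M_k)=0$ and $\|M_k\|\le e^{o(k)}$.
\end{prop}

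\begin{proof}
Let $V=\mathbb C^{n'}\otimes\mathbb C^n$ and write $Y\boxtimes X=Y\otimes X^T$. A linear map $\Phi$ from operators on $(\mathbb C^n)^{\otimes k}$ to operators on $(\mathbb C^{n'})^{\otimes k}$ corresponds to the operator $J$ on $V^{\otimes k}$ given by $\tr J(Y\boxtimes X)=\tr Y\Phi(X)$. The map is completely positive if and only if $J\ge0$. Put
\[
\pi_0(J)=\Phi^*(I),\qquad \pi_j(J)=(B_j^{-1/2})^{\otimes k}\Phi(A_j^{\otimes k})(B_j^{-1/2})^{\otimes k},
\]
where the adjoint is taken for the bilinear trace pairing. If $J\ge0$, then $\pi(J)$ is a margin of cost $0$. Its value at $z$ is $\tr JW_z^{\otimes k}$, where
\[
W_{(0,\rho)}=I\boxtimes\rho,\qquad W_{(j,\rho)}=B_j^{-1/2}\rho B_j^{-1/2}\boxtimes A_j .
\]

Let $\tn J$ be the least $\gamma$ for which there are $J_1,J_2$ with
\[
\begin{bmatrix}J_1&J\\J^*&J_2\end{bmatrix}\ge0,\qquad \pi(J_1)\le\gamma\one,\qquad\pi(J_2)\le\gamma\one .
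\]
This is a permutation invariant norm, and $\tn{J\otimes J'}\le\tn J\,\tn{J'}$. Let $\gamma_k$ be the least norm of a solution of $\pi(J)=\one_k$. Solutions exist for $k\ge m$, because the matrices $A_j^{\otimes k}$ are then linearly independent. We have $\gamma_{k+l}\le\gamma_k\gamma_l$, and we shall show that
\begin{equation}\label{gamma}
\lim\gamma_k^{1/k}\le1 .
\end{equation}
This suffices. Indeed, take an optimal $J$, and take $J,J_1,J_2$ invariant. Then $J^{\pm}=(J_1+J_2\pm(J+J^*))/4$ are positive, and $\pi(J^+)-\pi(J^-)=\one$. So $M_k=\pi(J^-)$ has the stated properties.

Identify an invariant $J$ with the homogeneous polynomial $J(\Xi)=\tr J\Xi^{\otimes k}$ on $\operatorname{End}V$. Multiplication of polynomials is the symmetrised tensor product. Summing the norms of homogeneous components therefore makes the polynomials a normed algebra. The equation $\pi(J)=0$ says that $J$ vanishes on the union $\mathcal Z$ of the linear spaces
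\[
\{I\boxtimes X\}\qquad\text{and}\qquad\{Y\boxtimes A_j\},\quad 1\le j\le m,
\]
where $X,Y$ are arbitrary matrices. The equation $\pi(J)=\one_k$ says that $J=\ell^k$ on $\mathcal Z$, where $\ell(I\boxtimes X)=\tr X$ and $\ell(Y\boxtimes A_j)=\tr YB_j$.

Take the quotient by the ideal of $\mathcal Z$ and complete it. In this commutative Banach algebra $\ell^k$ has norm $\gamma_k$. A character of the algebra is given on polynomials by evaluation at a point of $\mathcal Z$. Gelfand's spectral radius formula, applied to $\ell^m$, gives a point $\Xi\in\mathcal Z$ such that
\begin{equation}\label{char}
|\ell(\Xi)|=\lim\gamma_k^{1/k},\qquad |J(\Xi)|\le\tn J\quad\text{for all invariant }J .
\end{equation}

We claim that $\Xi$ lies in the polynomial hull of the compact set
\[
\mathcal K=\{W_z^{1/2}UW_{z'}^{1/2}:\ z,z'\in\Sigma,\ \|U\|\le1\}.
\]
Let $\Gamma=\sum_i\int W_{(i,\rho)}^{\otimes k}\,d\rho$, a positive definite operator. Given an invariant $J$, put
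\[
T=\Gamma^{1/2}J\Gamma^{1/2},\qquad J_1=\Gamma^{-1/2}|T^*|\Gamma^{-1/2},\qquad J_2=\Gamma^{-1/2}|T|\Gamma^{-1/2}.
\]
With these choices \eqref{definetti} gives $\tn J\le\poly(k)\|T\|_1$. Invariant operators form a space of dimension $\poly(k)$. By Carath\'eodory's theorem $\Gamma$ is a sum of $\poly(k)$ operators $\Gamma_a=c_aW_{z_a}^{\otimes k}$ with $0\le c_a\le m+1$. Since $\|T\|_1\le\sum_{a,b}\|\Gamma_a^{1/2}J\Gamma_b^{1/2}\|_1$, we get from \eqref{tracenorm} and \eqref{char}
\[
|J(\Xi)|\le\poly(k)\max_{\mathcal K}|J| .
\]
The set $\mathcal K$ is circled, so the same bound holds for all polynomials of degree at most $k$. Applying it to powers of a polynomial proves the claim.

Fix $\delta>0$. Every $W_z$ is at most $(1+\delta/2)W_{z'}$ for some positive definite $W_{z'}$. Hence $\mathcal K$ is covered by finitely many open sets
\[
\{Z:\|W_z^{-1/2}ZW_{z'}^{-1/2}\|<1+\delta\},
\]
with $W_z,W_{z'}$ positive definite. Apply Poletsky's theorem to their union, with $\varepsilon$ small. We obtain a disk $f$ with $f(0)=\Xi$, and measurable functions $W,W'$ on $\mathbb T$, each taking finitely many positive definite values of the form $W_z$, such that
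\begin{equation}\label{disk}
\int_{\mathbb T}\log\big\|W(\bar\zeta)^{-1/2}f(\zeta)W'(\zeta)^{-1/2}\big\|\le2\delta .
\end{equation}
The first coordinates of the points $z$ attached to $W$ and $W'$ define colourings $\sigma$ and $\tau$. Let $t=t(\sigma)$.

By the Wiener--Masani theorem $W=y^*y\boxtimes xx^*$, where $x,y$ and their inverses are bounded and holomorphic. Thus $W=E^*E$ with $E=y\boxtimes x$. Define $x',y',E'$ in the same way from $W'$. The function $(E(\bar\zeta)^*)^{-1}f(\zeta)E'(\zeta)^{-1}$ is bounded and holomorphic, so the logarithm of its norm is subharmonic. Write $\Xi=\Xi_1\boxtimes\Xi_2$. Then \eqref{disk} gives
\begin{equation}\label{centre}
\big\|(y(0)^*)^{-1}\Xi_1y'(0)^{-1}\big\|\ \big\|x'(0)^{-1}\Xi_2(x(0)^*)^{-1}\big\|\le e^{2\delta}.
\end{equation}

Let $A_\sigma=FF^*$ and $B_\sigma=GG^*$, and put $a=F^{-1}x$, $b=yG$. On the set $\{\sigma=0\}$, $b$ is unitary and $\|a\|_2=1$. On its complement, $a$ is unitary and $\|b\|_2=1$. It follows that
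\begin{equation}\label{ab}
\|a(0)\|_{2/(1-t)}\le1,\qquad\|b(0)\|_{2/t}\le1 .
\end{equation}
To see this, use the subharmonicity of $\log\|\wedge^rb\|$ for each antisymmetric tensor power. It shows that the singular values $s_i(b(0))$ are weakly log majorised by the numbers $\exp\int_{\sigma\ne0}\log s_i(b)$. This settles the case $t=0$, and for $t>0$ Jensen's inequality gives
\[
\sum_is_i(b(0))^{2/t}\le\frac1t\int_{\sigma\ne0}\|b\|_2^2=1 .
\]
The proof for $a$ is the same. Now \eqref{centre}, \eqref{ab}, the analogue of \eqref{ab} for $\tau$, and H\"older's inequality give
\begin{equation}\label{product}
\big\|P_B^{1/2}\Xi_1Q_B^{1/2}\big\|_{1/s}\ \big\|Q_A^{-1/2}\Xi_2P_A^{-1/2}\big\|_{1/(1-s)}\le e^{2\delta}.
\end{equation}

Since $\Xi\in\mathcal Z$, we may assume that $\Xi_1=I$ or that $\Xi_2=A_j$. In the first case
\[
|\ell(\Xi)|=|\tr\Xi_2|\le\big\|P_A^{1/2}Q_A^{1/2}\big\|_{1/s}\big\|Q_A^{-1/2}\Xi_2P_A^{-1/2}\big\|_{1/(1-s)},
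\]
and in the second
\[
|\ell(\Xi)|=|\tr\Xi_1B_j|\le\big\|P_B^{1/2}\Xi_1Q_B^{1/2}\big\|_{1/s}\big\|Q_B^{-1/2}B_jP_B^{-1/2}\big\|_{1/(1-s)}.
\]
By (i), each right hand side is at most the left hand side of \eqref{product}. Letting $\delta\to0$ proves \eqref{gamma}.
\end{proof}

In the second stage we turn the subexponential bounds on $\one+M_k$ into bounds close to $1$. Amplification problems of this kind are familiar from the generalised quantum Stein's lemma \cite{BP,La}. Our tool is a standard construction with Chebyshev polynomials \cite{KLS}, whose proof we include.

\begin{prop}\label{cheb}
For each $\varepsilon>0$ there is $\eta>0$ with the following property. For all large integers $K$ and all integers $0\le u\le\eta K$, there is a real polynomial $p$ of degree at most $\varepsilon K$ such that, at integer points $x$,
\[
p(x)=1\ \ (0\le x\le u),\qquad|p(x)|\le e^{-\eta K}\ \ (u<x\le K),
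\]
and $|p(x)|\le e^{\varepsilon K}$ for $|x|\le K$.
\end{prop}

\begin{proof}
Let $r=\lceil\eta K\rceil$, $d=\lfloor\varepsilon K/4\rfloor$ and $T(x)=T_d(1+(2r-x)/K)$, where $T_d$ is the Chebyshev polynomial. Then $|T|\le1$ on $[2r,K]$, $|T|\le6^d$ on $[-K,K]$, and $T\ge\frac12(1+\sqrt\eta)^d$ on $[0,r]$. The Lagrange polynomials $\ell_a$ for the nodes $0,\dots,2r$ satisfy
\[
\sum_a|\ell_a(x)|\le\frac{(4K)^{2r}}{(2r)!}\le(2eK/r)^{2r},\qquad|x|\le K .
\]
Put $p(x)=T(x)\sum_{a=0}^u\ell_a(x)/T(a)$. Since $\eta\log(1/\eta)=o(\sqrt\eta)$, this has the stated properties when $\eta$ is small.
\end{proof}

\begin{prop}\label{local}
Let $z\in\Sigma$ and $0<\delta<1/4$. There are margins $X$ of arbitrarily large degree $k$ such that
\[
0\le X\le(1-\delta)\one,\qquad X(z)>1-2\delta,\qquad\kappa(X)\le\delta k .
\]
\end{prop}

\begin{proof}
Every margin has the same value at $(0,A_j)$ and $(j,B_j)$. If $z$ is one of these two points, call the indices $0$ and $j$ \emph{active}. For any other $z=(i,\rho)$, only $i$ is active. The main step is the following assertion.

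\smallskip
$(*)$ \emph{For each $\varepsilon>0$ there are margins $X$ of cost $0$, with degrees $k$ running through an infinite sequence, such that $X(z)\to1$, $\|X\|\le e^{7\varepsilon k}$, and $X_i\le I$ for the active $i$.}
\smallskip

First suppose that the density matrix $\rho$ in $z$ is positive definite. Put $g=I\boxtimes\rho^{1/2}$ if $z=(0,\rho)$, and $g=\rho^{1/2}B_j^{-1/2}\boxtimes A_j^{1/2}$ if $z=(j,\rho)$. Then $g^*g=W_z$. Let $\mathcal E$ be a copy of $V$. To a vector $v\in(V\otimes\mathcal E)^{\otimes k}$ attach the margin
\[
X_v=\pi\big((g^{-1})^{\otimes k}(\tr_{\mathcal E}vv^*)((g^{-1})^{\otimes k})^*\big).
\]
It has cost $0$, and $X_v(z)=\|v\|^2$. Put $\nu_i(v)=\|(X_v)_i\|^{1/2}$, and
\[
h_0=g^{-1},\qquad h_j=(B_j^{-1/2}\boxtimes A_j^{1/2})g^{-1}.
\]
Regard $(h_i\otimes I)^{\otimes k}v$ as a matrix with rows indexed by $H_i^{\otimes k}$ and columns indexed by the remaining factors. Then $\nu_i(v)$ is the operator norm of this matrix. For active $i$, the operator $h_i$ is $\rho_i^{-1/2}$ on $H_i$ and the identity on the other factor of $V$. Here $\rho_i$ is a density matrix: it is $\rho^T$ or $\rho$ when one index is active, and $\rho_0=A_j^T$, $\rho_j=B_j$ when two are.

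Call an operator $q$ \emph{$\varepsilon$-cheap} if $\nu_i(qv)\le e^{\varepsilon k}\nu_i(v)$ for all $i$ and $v$. Suppose that $q$ acts on just one of the $k$ copies of $V\otimes\mathcal E$. Expanding $(h_i\otimes I)q(h_i\otimes I)^{-1}$ into products of a row operator and a column operator, we get
\begin{equation}\label{site}
\nu_i(qv)\le C_1\|q\|\nu_i(v),
\end{equation}
with $C_1$ independent of $k$. Next suppose that $q$ is a sum of operators each acting on at most $\beta k$ copies. Expand it in tensor products of an orthogonal basis of unitaries that includes $I$. The coefficients have modulus at most $\|q\|$. Counting the terms and using \eqref{site}, we get
\begin{equation}\label{low}
\nu_i(qv)\le e^{\phi(\beta)k}\|q\|\nu_i(v),\qquad\text{where }\phi(\beta)\to0\text{ as }\beta\to0 .
\end{equation}

We approximate two projections by cheap operators. The first is $(\psi\psi^*)^{\otimes k}$, for a unit vector $\psi\in V\otimes\mathcal E$. It is the projection onto the kernel of the sum of the $k$ copies of $I-\psi\psi^*$, and this sum has spectrum in $\{0,\dots,k\}$. Use Proposition \ref{cheb} with $u=0$, together with \eqref{low}. For each $\varepsilon'>0$ we find an $\varepsilon'$-cheap invariant operator exponentially close in norm to this projection.

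The second is a typical projection for $\rho_i$, where $i$ is active. Let $r_1\ge\dots\ge r_d>0$ be the eigenvalues of $\rho_i$, and work in a corresponding eigenbasis. Let $\Lambda$ be the sum of the $k$ copies of $\operatorname{diag}(1,\dots,d)$ on $H_i^{\otimes k}$. On vectors of weight $\mu$ it equals $\Lambda(\mu)=\sum_aa\mu_a$. If $\mu$ is a weight of $\mathcal U_\lambda$, then
\[
\Lambda(\mu)-\Lambda(\lambda)=\sum_{a<d}\sum_{b\le a}(\lambda_b-\mu_b)\ge\tfrac12\|\mu-\lambda\|_1 .
\]
Let $\Pi_\lambda$ be the Schur--Weyl projections. Let $\Theta_i$ project onto the span of the weight spaces in $\mathcal U_\lambda\otimes\mathcal S_\lambda$ for which
\[
\|\lambda-kr\|_1\le k^{2/3},\qquad\Lambda(\mu)-\Lambda(\lambda)\le k^{3/4}.
\]
We have $\tr\rho_i^{\otimes k}\Pi_\lambda\le\poly(k)e^{-\|\lambda-kr\|_1^2/2k}$ \cite{CM}. Together with the Chebyshev inequality for $\Lambda$, this gives $\tr\rho_i^{\otimes k}\Theta_i\to1$. On the range of $\Theta_i$ we have $\rho_i^{\otimes k}\ge e^{-k\mathsf h(r)-o(k)}$. An invariant positive operator $\omega$ supported there has multiplicities at least $\min\dim\mathcal S_\lambda$, so $\|\omega\|\le e^{-k\mathsf h(r)+o(k)}\tr\omega$. Hence
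\begin{equation}\label{typical}
\nu_i(\Theta_iw)\le e^{o(k)}\|w\|\qquad\text{for all symmetric }w .
\end{equation}

Take $p$ from Proposition \ref{cheb}, with $K=dk$, $u=\lfloor k^{3/4}\rfloor$ and a small enough value of its parameter. Put
\[
\widetilde\Theta_i=\sum_{\|\lambda-kr\|_1\le k^{2/3}}p(\Lambda-\Lambda(\lambda))\,\Pi_\lambda .
\]
Each $h_0,\dots,h_m$ is a product operator on $V$, so its $k$th tensor power commutes with $\Pi_\lambda$. Thus $\Pi_\lambda$ increases none of the norms $\nu_0,\dots,\nu_m$. By \eqref{low} we can arrange that, for some $0<\eta<\varepsilon$ and all large $k$, the operator $\widetilde\Theta_i$ is $\varepsilon$-cheap and $\|\widetilde\Theta_i-\Theta_i\|\le e^{-\eta k}$. Both $\Theta_i$ and $\widetilde\Theta_i$ commute with $\rho_i^{\otimes k}$. An operator on $H_i^{\otimes k}$ with this property multiplies each active $\nu$ by at most its operator norm. So if $\Theta$ and $\widetilde\Theta$ are the products of these operators over the active indices, then for active $i$ and all $v$,
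\begin{equation}\label{commute}
\nu_i(\Theta v)\le\nu_i(\Theta_iv)\le\nu_i(v),\qquad\nu_i((\widetilde\Theta-\Theta)v)\le3e^{-\eta k}\nu_i(v).
\end{equation}

We can now prove $(*)$. The margin $\one+M_k$ of Proposition \ref{signed} is $X_v$ for a symmetric $v$, and its value at $z$ is at least $1$. Normalising, we get symmetric unit vectors $v_k$ with $\nu_i(v_k)\le e^{o(k)}$ for all $i$. By the integral formula for the symmetric projection, there are unit vectors $\psi_k$ such that $a_k=\langle\psi_k^{\otimes k},v_k\rangle$ satisfies $|a_k|\ge1/\poly(k)$. Pass to a subsequence along which $\psi_k\to\psi$.

For active $i$, regard $\psi_k$ as a matrix with rows indexed by $H_i$. Then
\[
|a_k|\le\nu_i(v_k)\,\|\rho_i^{1/2}\psi_k\|_1^k .
\]
So $\|\rho_i^{1/2}\psi\|_1\ge1$. This norm is the fidelity of $\rho_i$ and the reduced density matrix of $\psi$ on $H_i$. The two therefore coincide, and $\nu_i(\psi^{\otimes k})=1$.

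Choose unitaries $U_k\to I$ with $U_k\psi_k=\psi$. By \eqref{site}, $U_k^{\otimes k}$ multiplies each $\nu_i$ by at most $(1+C_1\|U_k-I\|)^k=e^{o(k)}$. Let $q$ be an $(\eta/2)$-cheap invariant operator exponentially close to $(\psi\psi^*)^{\otimes k}$. Then
\[
a_k^{-1}qU_k^{\otimes k}v_k=\psi^{\otimes k}+w_k ,
\]
where $w_k$ is symmetric and exponentially small in Euclidean norm, and $\nu_i(\psi^{\otimes k}+w_k)\le e^{\eta k/2+o(k)}$ for all $i$. Put
\[
v_k'=\widetilde\Theta(\psi^{\otimes k}+w_k)=\Theta\psi^{\otimes k}+\Theta w_k+(\widetilde\Theta-\Theta)(\psi^{\otimes k}+w_k).
\]
We have $\|v'_k\|\to1$, and $\nu_i(v_k')\le e^{3\varepsilon k}$ for all $i$ and large $k$. For active $i$, \eqref{typical} and \eqref{commute} bound the three terms in the norm $\nu_i$ by $1$, $o(1)$ and $o(1)$. After division by a factor tending to $1$, the margins $X_{v_k'}$ satisfy $(*)$, with $6\varepsilon$ in place of $7\varepsilon$.

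Now suppose that $z=(i,\rho)$ with $\rho$ singular. Let
$\Delta(Z)=(1-\beta)Z+\beta(\tr Z)I/\dim H_i$, with $\beta>0$ small. Apply the preceding case to $(i,\Delta(\rho))$, and let $\Phi$ be the resulting completely positive map. If $i=0$, precede $\Phi$ by $\Delta^{\otimes k}$. If $i=j$, follow it by the $k$th tensor power of $Z\mapsto B_j^{1/2}\Delta(B_j^{-1/2}ZB_j^{-1/2})B_j^{1/2}$. This replaces $X_i$ by $\Delta^{\otimes k}(X_i)$. It multiplies the norms of the other components by at most $(1+O(\beta))^k$, because the $A_j$ and $B_j$ are positive definite. So $(*)$ holds in this case too.

It remains to suppress the inactive components. There are $c>0$, depending only on $z$, and margins $T$ of every large degree $l$, such that
\[
e^{-l}\one\le T\le\one,\qquad T(z)\to1,\qquad T_i\le e^{-cl}I\ \text{ for inactive }i .
\]
Indeed, for $z=(0,\rho)$ let $T_0$ be a test, with $e^{-l}I\le T_0\le I$, that accepts $\rho^{\otimes l}$ and rejects those $A_j^{\otimes l}$ with $A_j\ne\rho$, with exponentially small errors. Put $T_j=(\tr A_j^{\otimes l}T_0)I$. This also covers $z=(j,B_j)$. For $z=(j,\rho)$ with $\rho\ne B_j$, let $T_j$ be such a test for $\rho^{\otimes l}$ against $B_j^{\otimes l}$, and let all other components be $(\tr B_j^{\otimes l}T_j)I$.

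Take $l=\lceil7\varepsilon k/c\rceil$. Then $X\otimes T\le\one$, its value at $z$ tends to $1$, and its cost is at most $Cl$ by Proposition \ref{tame}. For small $\varepsilon$ and large $k$, the margin $(1-\delta)X\otimes T$ has the required properties.
\end{proof}

\begin{prop}\label{global}
For each $\delta>0$ there are $\eta>0$ and margins $X$ of arbitrarily large degree $k$ such that
\[
\kappa(X)\le\delta k,\qquad e^{-\eta k}\one\le\one-X\le2e^{-\eta k}\one .
\]
\end{prop}

\begin{proof}
We may assume $\delta<1/4$, and it is enough to obtain the cost $6C\delta k$. By Proposition \ref{local} and the compactness of $\Sigma$, there are finitely many margins $X^a$, of degrees $k_a\ge\log(1/\delta)$, with the following properties. Each $X^a$ has cost at most $\delta k_a$, each $Y^a=\one-X^a$ is tame, and at every $z\in\Sigma$ some $Y^a(z)$ is less than $2\delta$. Let $k_0=\sum k_a$, and let $K\ge k_0/\delta$ be a common multiple of the $k_a$.

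For a large integer $N$, expand $\bigotimes_b(X^b+Y^b)^{\otimes N}=\one$ into words. Let $U^a$ be the sum of the words in which $a$ is the first index with the fewest letters $Y^a$. Expand also $(X^a+Y^a)^{\otimes NK/k_a}=\one$. Let $V^a$ be the sum of the words in which the proportion of letters $Y^a$ is at most $4\delta$. The margin
\[
X=\sum_aU^a\otimes V^a
\]
has degree $k=N(k_0+K)$. By \eqref{rules} and Proposition \ref{tame},
\[
\kappa(X)\le CNk_0+\delta NK+4\delta CNK\le6C\delta k .
\]

We have $\one-X=\sum_aU^a\otimes(\one-V^a)\ge0$. The values of the words at $z$ are the probabilities of outcomes of independent coin tosses. By Hoeffding's inequality, $U^a(z)\le2e^{-\delta^2N/2}$ if $Y^a(z)>3\delta$, and $1-V^a(z)\le e^{-2\delta^2N}$ otherwise. So the values of $\one-X$ are exponentially small in $k$, uniformly on $\Sigma$. Average $X$ over all permutations. Then \eqref{definetti} gives $0\le\one-X\le e^{-\eta k}\one$ for some $\eta>0$ and all large $N$. Finally, multiply $X$ by $1-e^{-\eta k}$.
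\end{proof}

We now complete the proof of Theorem \ref{main}. Fix an integer $r\ge2$, and take $X$ from Proposition \ref{global} with $\delta=1/r$. The margin $Y=\one-X$ is tame, and
\[
\one_{rk}=X^{\otimes r}+\sum_{a=0}^{r-1}X^{\otimes a}\otimes Y\otimes\big((\one+M_k)-M_k\big)^{\otimes(r-1-a)}.
\]
Expand the last factor into words in $\one+M_k$ and $M_k$. Let $-E$ be the sum of the terms with a minus sign. Then $E\ge0$, and $\one+E$ is the sum of the other terms. Each word contains at most one letter $Y$. Therefore
\[
\kappa(E)\le2Ck,\qquad\kappa(\one+E)\le2Ck,\qquad\|E\|\le2re^{-\eta k}(1+2\|M_k\|)^r .
\]
Since $\|M_k\|\le e^{o(k)}$, we can fix $k$ so that $\|E\|\le1/2r$. Put
\[
x=rE,\qquad y=\one-x,\qquad p=\one+E .
\]
The margins $x$ and $p$ cost at most $2Ck$, and $y$ is tame, so it costs at most $Crk$.

For commuting variables with $x+y=p-x/r$ we have
\begin{equation}\label{identity}
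(x+y)^r=x^r+y\sum_{a=0}^{r-1}x^a(p-x/r)^{r-1-a}=x^r+y\sum_{a=0}^{r-1}c_ax^ap^{r-1-a},
\end{equation}
where
\[
c_a=\sum_{b=0}^a\binom{r-1-a+b}{b}\Big(-\frac1r\Big)^b .
\]
The terms of this sum alternate in sign and decrease in modulus, since successive ratios have modulus $(r-a+b)/((b+1)r)\le1$ for $b<a$. So $c_a\ge0$.

The identity \eqref{identity} holds for our margins if products are read as tensor products averaged over the permutations of the $r$ blocks. Its left hand side is then $\one_{r^2k}$. Its right hand side is a nonnegative combination of words, each containing $y$ at most once. By \eqref{rules},
\[
\kappa(\one_{r^2k})\le2Crk+Crk=\frac{3C}{r}\,r^2k .
\]
The sequence $\kappa(\one_k)$ is finite and subadditive, and $r$ was arbitrary. Hence $\kappa(\one_k)=o(k)$, which is (ii).

Proposition \ref{dpi} shows that $R(A,B)$ is at most the infimum in \eqref{rate}. Conversely, let $a,b$ be positive integers with $a/b$ below this infimum. Then $A^{\otimes b}$ and $B^{\otimes a}$ satisfy (i), and (ii) gives $R(A,B)\ge a/b$. This proves Theorem \ref{main}.

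We turn to Theorem \ref{all}. Nonnegative combinations and pointwise limits of divergences are divergences. Suppose that a divergence $D$ lies outside the closed cone generated by $\mathcal D$. By the separation theorem there are tuples $A^{(1)},\dots,A^{(r)}$ and real numbers $c_i$ such that
\[
\sum_ic_iD(A^{(i)})<0,\qquad\sum_ic_iD'(A^{(i)})\ge0\quad\text{for all }D'\in\mathcal D .
\]
Every $D'$ is nonnegative, so we may increase the $c_i$ slightly. We may thus take them rational, and then integral. Let $A$ be the tensor product of the $(A^{(i)})^{\otimes c_i}$ with $c_i>0$, and $B$ that of the $(A^{(i)})^{\otimes|c_i|}$ with $c_i<0$. Then $A$ and $B$ satisfy (i), while $D(A)<D(B)$. By (ii), $kD(B)\le(k+o(k))D(A)$, a contradiction. This proves Theorem \ref{all}.

\section{Remarks}

For diagonal tuples, the functions \eqref{D0} and \eqref{Dj} with $0<s<1$ are multiples of
$\log\tr\prod_jA_j^{\alpha_j}$. Here $\sum\alpha_j=1$, and either all $\alpha_j\ge0$ or only one of them is positive. Together with their limiting cases these are the divergences of \cite{MPST,FFHT}. So \eqref{rate} reduces to the known formula in the commuting case.

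Take $P_A=A_1^t$ and $Q_A=A_2^{t'}$, with $0\le t,t'\le1$. Then \eqref{D0} and \eqref{Dj} give multiples of the $\alpha$-$z$ R\'enyi divergences of Audenaert and Datta \cite{AD},
\[
\frac1{\alpha-1}\log\big\|A_1^{\alpha/2z}A_2^{(1-\alpha)/2z}\big\|_{2z}^{2z}.
\]
From \eqref{D0} we get the range $0<\alpha<1$, $z\ge\max\{\alpha,1-\alpha\}$. From \eqref{Dj} with $j=1$ we get the range $\alpha>1$, $\max\{\alpha/2,\alpha-1\}\le z\le\alpha$. These are precisely the ranges in which the divergence is monotone under channels, as determined by Zhang \cite{Zh}.

The $\alpha$-$z$ divergences, and those built from them with the means $\#_t$ as in \cite{BV,FMVW}, take the same value on a tuple and on its transpose. The following example shows that they cannot replace $\mathcal D$ in Theorem \ref{main}.

Let $FF^*=e^{\varepsilon H}$ on $\mathbb T$, where $H$ is a Hermitian step function with Fourier coefficients $H_k$, and let $S=F(0)F(0)^*$. Then $\langle x,Sx\rangle$ is the minimum of $\int\langle f,e^{\varepsilon H}f\rangle$ over antiholomorphic $f$ with $f(0)=x$. Solving this least squares problem by a Neumann series gives
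\[
\log S=\varepsilon H_0+\frac{\varepsilon^2}2\sum_{k>0}(H_k^*H_k-H_kH_k^*)+O(\varepsilon^3).
\]
Let $X_1,X_2,X_3$ be the Pauli matrices and $A_j=e^{\varepsilon X_j}/(2\cosh\varepsilon)$. Let $\sigma=\tau$ take the values $0,1,2$ on three equal arcs. Apart from a scalar that is even in $\varepsilon$,
\[
\log P_A=\frac\varepsilon3(X_1+X_2)+c\,\varepsilon^2X_3+O(\varepsilon^3),
\]
where $c$ is a nonzero multiple of $1-2^{-2}+4^{-2}-5^{-2}+\cdots$. The transposed tuple $A^T$ is unitarily equivalent to the one with $-\varepsilon$ in place of $\varepsilon$. Substituting in \eqref{Dj}, with $s=2/3$, we find
\[
D_3^{\sigma,\sigma}(A)-D_3^{\sigma,\sigma}(A^T)=-6c\,\varepsilon^3+O(\varepsilon^4).
\]
Reflecting the circle changes the sign of $c$. So for small $\varepsilon\neq0$ we have $R(A,A^T)<1$, although all the familiar divergences agree on $A$ and $A^T$.

Theorem \ref{main} has a consequence for majorisation with a catalyst. If $B\otimes Z\prec A\otimes Z$ for some tuple $Z$, then (i) holds. Conversely, if the infimum in \eqref{rate} exceeds $1$, choose $k$ with $B^{\otimes k}\prec A^{\otimes k}$. The usual choice
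\[
Z=\frac1k\bigoplus_{a=0}^{k-1}A^{\otimes a}\otimes B^{\otimes(k-1-a)}
\]
then gives $B\otimes Z\prec A\otimes Z$.

Some questions remain. Positive definiteness is used throughout, and we do not treat singular tuples. The proof gives no estimate for $l_k$. Finally, the infimum in \eqref{rate} involves only single copies of the matrices, but it ranges over all colourings. It would be of interest to know how many arcs are needed to approximate it to a given accuracy.

\end{document}
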